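# Approximate relations between values of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beukers proved that exact algebraic relations between values of E-functions lift to functional relations. We prove that approximate relations lift too, with an exponent that is optimal up to an absolute factor. It depends neither on the number field nor on the size of the differential system. We obtain the optimal exponent outside a sparse set of heights, and at all heights for rational data. Consequently every transcendental value of an E-function at an algebraic point is an S-number, every real irrational value has irrationality exponent at most 9/2, and the decimal expansion of $e$ is not automatic.

## 1. Results

An E-function is a series $\sum c_jz^j/j!\in\overline{\mathbb Q}[[z]]$ that satisfies a linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $c_j$ and the common denominator of $c_0,\dots,c_j$ grow at most exponentially. Let $\mathbf E$ be the ring of values of E-functions at algebraic points, or equivalently at $1$. Let $\mathbf E_K$ be the ring of values at $1$ of E-functions with coefficients in $K$.

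Let $f$ be a vector of E-functions with $f'=Af$, where $A$ is a matrix over $\overline{\mathbb Q}(z)$. Let $\xi\ne0$ be algebraic and not a pole of $A$. A homogeneous polynomial $P(X)$ *lifts* if $P(X)=Q(\xi,X)$ for some $Q\in\overline{\mathbb Q}[z,X]$, homogeneous in $X$, with $Q(z,f(z))=0$. Beukers' theorem [Be] says that $P$ lifts whenever $P(f(\xi))=0$.

### Previous work

Other proofs of Beukers' theorem are given in [An2] and [AF2]. The best quantitative results that I know are as follows.

- For a system of size $N$ over a number field of degree $d$, a nonzero linear form in the values, with integral coefficients of size $H$, is $\gg H^{1-dN^d-\varepsilon}$ (Fischler–Rivoal [FR1]). The case $d=1$ goes back to Shidlovskii [Sh].
- A nonzero value of an integer polynomial of degree $\delta$ is $\gg H^{-C\delta^t}$ (Adamczewski–Faverjon [AF1, AF2]). Here $C$ depends on the data and $t$ is the transcendence degree of the whole system. In [AF1] it is conjectured that all transcendental elements of $\mathbf E$ are S-numbers.
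- Irrational elements of $\mathbf E_{\mathbb Q}$ have irrationality exponent $2$ (Fischler–Rivoal [FR2], after Zudilin). Chudnovsky [Ch] announced an optimal linear independence measure over $\mathbf E_{\mathbb Q}$, but his zero estimate has a gap; see [FR2].
- For the number of distinct blocks of digits of $e$, only linear lower bounds are known [BK]. Adamczewski [Ad] asks for a proof that its decimal expansion is not automatic.

### New results

Call $\Sigma\subset[0,\infty)$ *sparse* if, for some $\Omega>1$, the set $\Sigma\cap[1,X]$ is covered by $O(\log\log X)$ intervals $[Y,\Omega Y]$ as $X\to\infty$. Covering all of $[1,X]$ takes $\asymp\log X$ such intervals. Sparseness is preserved by finite unions and by changing elements by bounded factors.

**Theorem 1 (approximate relations lift).** *Let $f,\xi$ be as above. Let $\mathcal V$ be a finitely generated $\mathbb Z$-module of homogeneous polynomials of one degree, with algebraic coefficients. Let $|P|$ be the maximum norm in a basis of $\mathcal V$. Suppose that $\{P(f(\xi)):P\in\mathcal V\}$ has rank $n\ge2$. For every $\varepsilon>0$ there is $c>0$ such that every nonzero $P\in\mathcal V$ with*
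$$|P(f(\xi))|<c\,|P|^{\,1-\frac92(n-1)-\varepsilon}$$
*lifts. The exponent can be replaced by $1-n-\varepsilon$ when $\log|P|$ lies outside a certain sparse set. If the values lie in $\mathbf E_{\mathbb Q}$, it can be so replaced for all $P$.*

For real values, Dirichlet's principle shows that $1-n$ is best possible. Theorem 1 follows from Beukers' theorem and the next result.

**Theorem 2.** *Let $n\ge2$, and let $\theta_1,\dots,\theta_n\in\mathbf E$ be linearly independent over $\mathbb Q$. Put $\Lambda(x)=\sum\theta_jx_j$ for $x\in\mathbb Z^n\setminus\{0\}$, and let $\varepsilon>0$.*

*(a) There is $c>0$ with $|\Lambda(x)|\ge c|x|^{1-\frac92(n-1)-\varepsilon}$ for all $x$.*

*(b) The numbers $\log|x|$, for the solutions of $|\Lambda(x)|\prod_j\max(1,|x_j|)\le|x|^{1-\varepsilon}$, form a sparse set.*

*(c) If all $\theta_j\in\mathbf E_{\mathbb Q}$, the inequality in (b) has finitely many solutions.*

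For a place $v$ of a number field $K$, let $|\cdot|_v$ extend a usual absolute value of $\mathbb Q$, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Use maximum norms for vectors, and put $h(x)=\sum_v n_v\log|x|_v$ and $H(x)=e^{h(x)}$. Represent each archimedean $v$ by an embedding $\sigma_v:K\to\mathbb C$.

**Theorem 3 (a subspace theorem for E-values).** *Let $S$ be a finite set of places of $K$ containing the archimedean ones. For $v\in S$ let $L_{v,1},\dots,L_{v,n}$ be independent linear forms in $n\ge2$ variables. Assume that their coefficients lie in $\mathbf E$ for archimedean $v$, and in $K$ otherwise. For $\varepsilon>0$, consider the solutions $x\in\mathbb P^{n-1}(K)$ of*
$$\prod_{v\in S}\prod_{j=1}^n\left(\frac{|L_{v,j}(x)|_v}{|x|_v}\right)^{n_v}\le H(x)^{-n-\varepsilon}.\tag{1}$$

*(a) Outside finitely many proper subspaces, their heights $h(x)$ form a sparse set.*

*(b) Suppose that $K$ is $\mathbb Q$ or imaginary quadratic, $S=\{\infty\}$, and the coefficients lie in $\mathbf E_K$. Then all solutions lie in finitely many proper subspaces.*

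**Corollary 4.** *Let $\theta\in\mathbf E$.*

*(a) If $\theta$ is transcendental, Mahler's exponents satisfy $w_n(\theta)\le\frac92n-1$, so $\theta$ is an S-number. If moreover $\theta\in\mathbf E_{\mathbb Q}$, then $w_n(\theta)=n$ for all $n$.*

*(b) If $\theta$ is real and irrational, its irrationality exponent is at most $9/2$.*

*(c) If $\theta$ is real and irrational, the number of distinct blocks of length $N$ in its expansion in any integer base $b\ge2$ is not $O(N)$. In particular, the expansion is not automatic.*

The constant in Theorem 2(a) is ineffective. The conjectured irrationality exponent $2$ on all of $\mathbf E$ is not proved here. In a few small cases older bounds are numerically better, such as the bound $4$ for $e^{\sqrt2}$ [FR2].

### Method

We use Roth's method with truncated E-functions as targets. After rescaling $z$, a truncation of order $N$ has height $O(N)$, while its error is about $1/N!$. Nonvanishing comes from a product theorem along the leaves of the differential equation.

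Several ideas are borrowed. The adjoint variables come from Chudnovsky's graded Padé approximations [Ch]. The zero estimate follows the pattern of Philippon [Ph] and Faltings [Fa], and the use of filtrations follows Faltings–Wüstholz [FW]. Truncating a flow without changing a weighted order also occurs in OpenAI's 2026 work on $\pi$ and in its adaptation [LJZ]. Section 7 adapts arguments of Schmidt, Davenport and Evertse [BG, Ch. 7]. Corollary 4(c) uses the idea of Adamczewski–Bugeaud [AB].

## 2. Quoted results

The height of a polynomial, or of an affine point, is the height of the vector formed by $1$ and its coefficients or coordinates. Besides standard algebraic geometry and height inequalities, we use the following four results.

**(A) André** [An1, Théorèmes 4.2, 4.3]. Every E-function is annihilated by a differential operator whose only singularities are $0$ and $\infty$, and which has a basis of solutions $(E_1,\dots,E_r)z^\Gamma$. Here the $E_j$ are E-functions and $\Gamma$ is a rational triangular matrix.

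**(B) Bézout inequalities** [MS, Theorem 1.1 and the bound following it]. Consider $c$ polynomials in $c$ variables over $\overline{\mathbb Q}$, of height at most $h$ and of degree at most $e_j$ in the $j$-th variable, where $e_j\ge1$. They have at most $c!\,e_1\cdots e_c$ isolated zeros, counted with multiplicity. An isolated zero $y$ of multiplicity $\mu$ satisfies
$$\mu\, e_j\,h(y_j)\le c!\,e_1\cdots e_c\,\bigl(h+O(e_1+\dots+e_c)\bigr).$$
(In [MS], use the canonical height of the $j$-th coordinate. First translate any zero coordinate of $y$ by $1$.)

**(C) Siegel's lemma** [BV]. A nonzero subspace $V\subset K^N$ contains a nonzero vector of height at most $h(V)/\dim V+O_K(1)$. The height $h(V)$ is at most the sum of the Euclidean heights of any basis, or of any independent set of defining equations, over $\overline{\mathbb Q}$.

**(D) Minkowski's second theorem** [BV]. Fix $L_v\in\mathrm{GL}_n(K_v)$, equal to the identity outside $S$. A *box* is a set
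$$\mathfrak B=\{y\in K^n:|L_{v,j}(y)|_v\le A_{v,j}\text{ for all }v,j\}.$$
Here, for $v\notin S$, we require $A_{v,j}=A_v\in|K^*|_v$, with almost all $A_v=1$. Put $\operatorname{vol}\mathfrak B=\prod_{v,j} A_{v,j}^{n_v}$. The successive minima for dilation at the archimedean places satisfy $\lambda_1\cdots\lambda_n\asymp1/\operatorname{vol}\mathfrak B$.

## 3. The differential model

In Sections 3–6 we fix $K$, $S$, and matrices $L_v$ ($v\in S$) with $n$ columns. Their rows are the forms $L_{v,j}$. For finite $v$ the entries lie in $K$. For archimedean $v$ we assume $L_v=(\sigma_vE_v)(1)$, where $E_v$ is a matrix of E-functions over $K$.

In a larger number field, a place above $v$ inherits $L_v$, and an archimedean one is represented by an embedding extending $\sigma_v$. Any matrices over $\mathbf E$ have the required form once $K$ is a large enough Galois extension of $\mathbb Q$.

For each entry $E$ of each $E_v$, take the companion system given by (A), and form the direct sum. It has a fundamental matrix $\Phi z^\Gamma$, where the entries of $\Phi$ are E-functions divided by powers of $z$. The function $\det\Phi$ has exponential type and no zero in $\mathbb C^*$. It therefore equals $cz^je^{\beta z}$ with $c,\beta$ algebraic, so $\Phi^{-1}$ has the same form as $\Phi$.

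Choose an integer $q\ge1$ such that $q\Gamma$ has integer eigenvalues, and substitute $z^q$ for $z$. Changing notation, we obtain a system $f'=Af$ of some size $r$ over $\overline{\mathbb Q}[z^{\pm1}]$, with the following properties.

- It has an entire solution $f$ with blocks $(E,E',\dots)(z^q)$.
- The adjoint system $a'=-A^ta$ has a fundamental matrix $\Phi z^\Gamma$ with $\Gamma$ rational and nilpotent.
- The entries of $\Phi^{\pm1}$ lie in the ring generated by $z^{\pm1}$ and E-functions of $z^q$.

Let $a^0$ equal $(1,0,\dots,0)$ in every block, and let $\alpha$ solve the adjoint system with $\alpha(1)=a^0$. For archimedean $v$, define $F_v(z,a)$ by replacing each entry of $E_v$ by the scalar product of the corresponding blocks of $a$ and $f(z)$. These products are constant along $a=\alpha(z)$. Hence, under every embedding extending $\sigma_v$,
$$F_v(z,\alpha(z))=L_v.\tag{2}$$
For finite $v$ put $F_v=L_v$.

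Let $B\subset\mathbb A^{1+r}$ be the Zariski closure of the leaf $(z,\alpha(z))$. Write $\dim B=1+\tau$, and let $R$ be the coordinate ring of $B$. Let $R_M$ be the image in $R$ of the polynomials of degree at most $M$ in $a$. It is a free $\overline{\mathbb Q}[z]$-module, whose rank is a polynomial of degree $\tau$ in $M$ for large $M$.

**Lemma 5.** *The field $\overline{\mathbb Q}(z)$ is algebraically closed in $\operatorname{Frac}R$. Near $b^0=(1,a^0)$, the variety $B$ is defined by $r-\tau$ equations whose Jacobian with respect to $a$ has full rank at $b^0$.*

*Proof.* Elements of $\operatorname{Frac}R$ are rational in $\log z$ over the field of meromorphic functions on $\mathbb C$. An algebraic one has a finite orbit under $\log z\mapsto\log z+2\pi i$, so it does not involve $\log z$. It is then meromorphic and algebraic, hence rational.

The local flow of the adjoint system preserves $B$. The leaf is Zariski dense, so it meets the smooth locus arbitrarily near $b^0$. Thus $b^0$ is smooth. Finally, $dz\ne0$ on the tangent to the leaf, which gives the claim about the Jacobian. ∎

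By Lemma 5, $\mathcal R=\bigoplus_M R_M\otimes_{\overline{\mathbb Q}[z]}\overline{\mathbb Q}[[z]]$ is a domain. It is finitely generated over $\overline{\mathbb Q}[[z]]$. Write $\operatorname{ord}$ for the $z$-adic order.

**Lemma 6.** *Let $V\subset\mathcal R$ be a finite-dimensional $\overline{\mathbb Q}$-space. There is $c$ such that, for every $\overline{\mathbb Q}$-domain $\mathcal S$, every nonzero $\varphi\in V\otimes\mathcal S$ and every $G\in\mathcal R\otimes\mathcal S$,*
$$\operatorname{ord}(\varphi G)\le\operatorname{ord}G+c.$$
*This remains true if $\varphi$ is changed by a multiple of $z^{c+1}$.*

*Proof.* The normalization of $\mathcal R$ is finite over $\mathcal R$. Let $\nu_1,\dots,\nu_s$ be its divisorial valuations above $z$, normalized by $\nu_i(z)=1$. By the Artin–Rees lemma, $\operatorname{ord}$ and $\min_i\nu_i$ differ by a bounded amount.

Extend these functions to $\mathcal R\otimes\mathcal S$ by taking minima over coordinates in a basis of $\mathcal S$. Each $\nu_i$ remains a valuation, because its residue field tensored with $\mathcal S$ over $\overline{\mathbb Q}$ is a domain. Each $\nu_i$ takes finitely many values on $V\setminus\{0\}$. This proves the inequality, and the last assertion follows from it. ∎

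To check that $\varphi\neq0$ we use the following remark. Suppose that a polynomial in $a$ with entire coefficients is zero in $R_M\otimes\overline{\mathbb Q}[[z]]$. Its coordinates in a basis of $R_M$ are entire functions with zero Taylor series. Hence it vanishes at $b^0$.

## 4. A zero estimate

### 4.1 Generic points

Consider a sequence of points $x\in\mathbb P^{n-1}(K)$ with $h(x)\to\infty$, normalized by $x_n=1$. Call $(x_1,\dots,x_k)$ *generic* if for each $\delta$ there is $\eta>0$ such that, eventually, it is a zero of no nonzero polynomial over $\overline{\mathbb Q}$ of degree at most $\delta$ and height at most $\eta h(x)$. Call the sequence generic if this holds with $k=n-1$.

It suffices to test polynomials over $K$. To see this, apply (C) to the span of the conjugates over $K$ of a polynomial.

**Lemma 7.** *Take any sequence with $h(x)\to\infty$. After passing to a subsequence and permuting coordinates, we can normalize $x_n=1$, and $(x_1,\dots,x_k)$ is generic for some $1\le k<n$. Moreover, for $k<j<n$ there are polynomials $G_j(X_1,\dots,X_k,X_j)$, of bounded degree and height $o(h(x))$, with $G_j(x)=0$ and $(\partial G_j/\partial X_j)(x)\ne0$.*

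*Proof.* Examine the coordinates in turn, keeping a coordinate if genericity is preserved. Otherwise pass to a subsequence on which there is a relation $G_j$ of bounded degree and height $o(h(x))$. By genericity, it stays nonzero when the kept coordinates are substituted. A suitable derivative in $X_j$ then has $x_j$ as a simple root. Finally, $k=0$ would give $h(x)=o(h(x))$. ∎

Let $Y\subset\mathbb A^{n-1}$ be the unique component through $x$ of the common zeros of the $G_j$. It has dimension $k$. For a generic sequence, $Y=\mathbb A^{n-1}$.

### 4.2 Parameters

Fix $m\ge1$. From a sequence as in Lemma 7, take a sequence of $m$-tuples $(x^{(1)},\dots,x^{(m)})$, with varieties $Y_i$ and heights $h_i$. We assume that $h_1\to\infty$ and that the tuples are of one of two kinds.

- **Lacunary:** $(\log h_{i+1})/h_i\to\infty$. Each index $i$ forms its own *group*.
- **Clustered:** $h_{i+1}/h_i\to\infty$ and $\log h_m/\log h_1\to1$. All indices form one group.

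Let $l$ be the number of groups. Put
$$\gamma(N)=\prod_{p\le N}p^{1/(q(p-1))}.$$
This is an algebraic integer, and $h(\gamma(N))=\log\gamma(N)=q^{-1}\log N+O(1)$.

Fix $u^*>0$, $\lambda>0$ and an integer $\kappa>\lambda$. Put $N_i=\lceil q(u^*+1)h_i/\log h_i\rceil$. For a group $g$ with first index $i$, put $\gamma_g=\gamma(N_i)$. For a large parameter $T$, put
$$d_i=\lfloor T/h_i\rfloor,\qquad M_i=\kappa d_i,\qquad D_g=\lfloor\lambda T/\log\gamma_g\rfloor .$$

**Order of limits.** First $T\to\infty$, and then the tuple moves along its sequence. Thus $A=o(A')$ means that $\limsup_{T\to\infty}|A/A'|$ tends to $0$ along the sequence. The word "eventually" is used in the same sense. Constants $c,C$ and implied constants are independent of the tuple and of $T$.

For $i\in g$ we eventually have $D_g<N_iM_i=O(D_g)$. Also $M_i=o(D_g)$ and $D_g=o(T)$. Every later $M_{i'}$, and the number $D_{g'}$ of every later group, is $o(M_i)$.

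We use one variable $z_g$ for each group, and variables $a^{(i)},X^{(i)}$ for each index, with $X^{(i)}_n=1$. Let $\mathcal X$ be defined by $(z_g,a^{(i)})\in B$ and $X^{(i)}\in Y_i$, for $i\in g$. By Lemma 5 it is an integral variety of dimension $l+m(\tau+k)$. It contains the point
$$p^0:\quad z_g=1,\quad a^{(i)}=a^0,\quad X^{(i)}=x^{(i)}.$$
Put $w_g=z_g/\gamma_g$. Let $\hat h(G)$ be the height of $G$ when written in the variables $w_g$ instead of $z_g$.

The matrix
$$U(z,t)=\Phi(z(1+t))\,(1+t)^\Gamma\,\Phi(z)^{-1}$$
transports solutions of the adjoint system from $z$ to $z(1+t)$. By the differential equation, its coefficient of $t^j$ is a Laurent polynomial in $z$ with exponents $O(j)$. Let $U_i$ be its truncation to degree $N_i$ in $t$. Let $F_{v,i}$ be the truncation of $F_v$ to degree $N_i$ in $z$.

**Lemma 8.** *For $i\in g$ and $z=z_g$, both $\hat h(F_{v,i})$ and $\hat h(U_i)$ are $o(h_i)$. At archimedean places, $F_v-F_{v,i}=O(e^{-u^*h_i})$ for bounded $z,a$.*

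*Proof.* Write $N=N_i$ and $\gamma_g=\gamma(N')$, so that $N'\le N$ and $\log N'\sim\log N$. Consider the numbers $\gamma_g^{qj}/j!$ for $j\le CN$. Their archimedean absolute values are at most $\exp(\gamma_g^q)=e^{O(N)}$. They are integral at primes $p\le N'$. The other primes contribute to their joint height at most
$$\sum_{N'<p\le CN}\frac{CN\log p}{p-1}=O\bigl(N(1+\log(N/N'))\bigr)=o(N\log N)=o(h_i).$$
The remaining factors in the coefficients of $F_{v,i}$ and $U_i$ have joint height $O(N)$. They are the numbers $c_j$ of fixed E-functions, bounded powers of $\gamma_g$, binomial coefficients, and coefficients of bounded powers of $\log(1+t)$.

The tail is at most $C^N/\lfloor N/q\rfloor!=e^{-(u^*+1+o(1))h_i}$. ∎

### 4.3 Local projection onto $\mathcal X$

Let $\mathbf g(y)=0$ be a system of equations of bounded degree in boundedly many variables. Let $J$ be its square Jacobian with respect to some chosen variables, and put $\Delta=\det J$. For an increment $Z$ in those variables, write
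$$\mathbf g(y+\Delta Z)=\mathbf g(y)+\Delta JZ+\Delta^2\tilde{\mathbf g}(y,Z).$$
The polynomial $\tilde{\mathbf g}$ has order at least $2$ in $Z$. The equation
$$Z=-\operatorname{adj}(J)\bigl(\zeta+\tilde{\mathbf g}(y,Z)\bigr)$$
has a unique solution $Z(y,\zeta)$ that is a power series in $\zeta$ without constant term. It satisfies $\mathbf g(y+\Delta Z)=\mathbf g(y)-\Delta^2\zeta$.

By recursion and the method of majorants, the coefficient of $\zeta^\nu$ is a polynomial in $y$ of degree $O(|\nu|)$ and of $v$-adic norm at most $A_v^{|\nu|}$. Here $A_v\geq1$ and $\sum n_v\log A_v=O(1+h(\mathbf g))$.

Near a zero $y^0$ of $\mathbf g$ with $\Delta(y^0)\ne0$, the map
$$\pi(y)=y+\Delta\,Z(y,\mathbf g(y)/\Delta^2)\tag{3}$$
is the projection onto $\mathbf g=0$ along the chosen variables. By (3), its Taylor coefficients of order $j\ge1$ at $y^0$ are at most $B_v^j$, where $B_v\ge1$ and $\sum n_v\log B_v=O(1+h(\mathbf g)+h(y^0))$.

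Apply this to the local equations $\mathbf g_i$ of $B\times Y_i$ given by Lemmas 5 and 7. Call the determinant $\Delta_i$, and note that $\hat h(\mathbf g_i)=o(h_i)$. The projection fixes $z_g$. It is the product of a fixed projection onto $B$ and a projection onto $Y_i$. Write $B_v$ for the bounds of the fixed projection, and $B_{i,v}\ge B_v$ for those of the product. Then
$$\sum n_v\log B_v=O(1),\qquad\sum n_v\log B_{i,v}=O(h_i).\tag{4}$$
Together these maps give a projection $\pi$ onto $\mathcal X$ near $p^0$.

### 4.4 The index

We work on the open set where all $z_g\neq0$. At a point $p$, expand a function $G$ by substituting
$$z_g\mapsto z_g(1+t_g),\qquad(a^{(i)},X^{(i)})\mapsto\bigl(U(z_g,t_g)a^{(i)},X^{(i)}\bigr)+s_i.\tag{5}$$
Give $t_g$ the weight $1/D_g$, and give the components of $s_i$ the weight $1/M_i$. The *index* $\operatorname{ind}_pG$ is the least weight of a monomial in the expansion.

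Replacing $U$ by $U_i$ changes $s_i$ by $O(t_g^{N_i+1})$, which has larger weight than $s_i$. So this truncation changes neither the index nor the terms of least weight.

For a Laurent polynomial $G$, let $G_\nu$ be the coefficient of the monomial $\nu$ in $(t,s)$ in the *truncated* expansion, regarded as a function of the point. Then
$$\operatorname{ind}_pG_\nu\ge\operatorname{ind}_pG-\operatorname{wt}(\nu).\tag{6}$$
Indeed, compose the truncated substitution in $(t,s)$ with (5) in $(t',s')$. By the cocycle identity for $U$, the result is (5) with parameters $t_g+t'_g+t_gt'_g$ and $s_i+O(s'_i)+O(t_g^{N_i+1})$. Its weighted order in all the variables is therefore at least $\operatorname{ind}_pG$. This gives (6).

The first-order coefficients are derivations. Those of $s_i$ are the partial derivatives in $a^{(i)},X^{(i)}$. That of $t_g$ is the vector field $\delta_g$ of the flow. It equals $z_g\partial/\partial z_g$ plus a combination of the derivatives in the $a^{(i)}$, $i\in g$.

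Call a family of polynomials *small* if its degrees are $O(D_g)$ in $z_g$ and $O(M_i)$ in $(a^{(i)},X^{(i)})$, and its joint height $\hat h$ is $o(T)$. If $G$ is small, then so is the family of all $G_\nu$, after multiplication by a monomial in the $w_g$. This follows from Lemma 8, from $N_iM_i=O(D_g)$, and from $M_i\,o(h_i)=o(T)$.

**Proposition 9.** *Let $P$ be small and not identically zero on $\mathcal X$. For every fixed $0<\vartheta<1$, eventually $\operatorname{ind}_{p^0}(P\circ\pi)<\vartheta$.*

*Proof.* Suppose not. In this proof, constants may depend on $\vartheta$.

*Step 1: passing to polynomials.* In $P$, substitute $y+\Delta_iZ(y,\zeta_i)$ for the variables of index $i$, for every $i$. Delete the terms of degree greater than $M_i$ in some $\zeta_i$. Then put $\zeta_i=\mathbf g_i/\Delta_i^2$ and multiply by $\prod\Delta_i^{2M_i}$.

By §4.3, the result $\tilde P$ is a small polynomial. Near $p^0$ it is congruent to $\prod\Delta_i^{2M_i}\cdot(P\circ\pi)$ modulo $\sum_i(\mathbf g_i)^{M_i+1}$.

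The components of $\mathbf g_i$ vanish on the leaf through $p^0$, so they have index at least $1/M_i$. Let $\mathcal P$ consist of $\tilde P$ and the $M_i$-th powers of these components. This family is small, and its members have index at least $\vartheta$ at $p^0$. Near $p^0$, its common zeros form a proper closed subset of $\mathcal X$.

*Step 2: a component of high multiplicity.* Let $s$ be the ambient dimension, and put $\vartheta'=\vartheta/(s+1)$. For $1\le j\le s+1$, consider the closed set where all members of $\mathcal P$ have index at least $j\vartheta'$. These sets decrease and contain $p^0$. Two consecutive ones have the same dimension at $p^0$, so they share an irreducible component $Z\ni p^0$. We have $Z\subsetneq\mathcal X$. Let $c$ be the ambient codimension of $Z$.

The larger of the two sets is defined by polynomials $G_\nu$ with $G\in\mathcal P$. By (6), these have index greater than $\vartheta'$ everywhere on $Z$. Choose $c$ general linear combinations of them, with roots of unity as coefficients. We obtain small polynomials $Q_1,\dots,Q_c$ having $Z$ as a component of their common zeros. Let $\mu$ be its multiplicity.

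Put $D(\xi)=D_g$ for $\xi=w_g$ or $\delta_g$. Put $D(\xi)=M_i$ for a coordinate or a partial derivative of index $i$. If $\partial_1,\dots,\partial_c$ are among our derivations and form a basis of the generic normal space of $Z$, then
$$\mu\gg D(\partial_1)\cdots D(\partial_c).\tag{7}$$

To prove this, work in the ambient local ring at $Z$. Choose generators $y_j$ of its maximal ideal $\mathfrak m$ that are dual to the $\partial_j$ modulo $\mathfrak m$. List the multi-indices $\beta$ with $\beta_j\le\vartheta'D(\partial_j)/s$ in order of increasing total degree. Impose the conditions $\partial_1^{\beta_1}\cdots\partial_c^{\beta_c}G\in\mathfrak m$ one at a time. By Leibniz's rule this gives a chain of ideals. Testing on $y^\beta$ shows that it is strictly decreasing. By (6), all these ideals contain the $Q_j$. This proves (7).

*Step 3: Bézout.* Let $E$ be a set of coordinates forming a transcendence basis on $Z$, and put $\Pi(E)=\prod_{\xi\notin E}D(\xi)$. Specialize $E$ to general roots of unity. We obtain $[\overline{\mathbb Q}(Z):\overline{\mathbb Q}(E)]$ points of $Z$, each an isolated zero of multiplicity $\mu$ of the specialized $Q_j$. The points $p$ arising in this way are Zariski dense in $Z$. By (B),
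$$\mu\,[\overline{\mathbb Q}(Z):\overline{\mathbb Q}(E)]\ll\Pi(E),\qquad \mu\,D(\xi)\,h(\xi(p))\le\Pi(E)\,o(T)\quad(\xi\notin E).\tag{8}$$

Order the coordinates in blocks, group after group. Within a group, put the blocks $(a^{(i)},X^{(i)})$ in increasing order of $i$, followed by the block $w_g$. Choose a transcendence basis $E_0$ greedily, from the last block to the first.

The derivations of any initial segment of blocks span the coordinate directions of that segment. Their image in the normal space therefore has dimension equal to the number of coordinates of the segment outside $E_0$. So there is a normal basis $\mathcal D$ having, in each block, as many derivations as there are coordinates outside $E_0$. By (7),
$$\mu\gg\Pi(E_0).\tag{9}$$

*Step 4: the shape of $Z$.* A coordinate $\xi\notin E_0$ is algebraic over a minimal subset of $E_0$. This subset lies in the block of $\xi$ and in later blocks. Any member $\xi'$ of it can be exchanged with $\xi$, so (8) and (9) give $D(\xi)\ll D(\xi')$.

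If $w_g\notin E_0$, it follows that $w_g$ is constant on $Z$, and hence equal to $1/\gamma_g$. Then (8) and (9) give $D_g\log\gamma_g=o(T)$, which is false. So every $w_g$ lies in $E_0$.

It also follows that each coordinate of block $i\in g$ is algebraic over $w_g$ and the part of $E_0$ in block $i$. Let $Z_i$ be the closure of the projection of $Z$ to $(z_g,a^{(i)},X^{(i)})$. Then
$$\dim Z=l+\sum_i(\dim Z_i-1).\tag{10}$$

In the normal space, $\delta_g$ is a combination of members of $\mathcal D$ from blocks before $w_g$. Suppose that one from a block $i\in g$ occurs. Exchanging it with $\delta_g$ in (7) gives $\mu\gg(D_g/M_i)\Pi(E_0)$, contrary to (8). Hence $\delta_g$ is tangent to $Z$ modulo directions of earlier groups. It is therefore tangent to $Z_i$ for each $i\in g$.

Let $Y'_i$ be a component through $x^{(i)}$ of the fibre of $Z_i\subset B\times Y_i$ over $b^0$. Since $Z_i$ is invariant and the leaf is dense in $B$, we have $B\times Y'_i\subset Z_i$. The fibre dimension theorem then gives $Z_i=B\times Y'_i$. By (10) and $Z\ne\mathcal X$, some $Y'_i$ has dimension less than $k$.

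*Step 5: a forbidden relation.* For this $i$, take a minimal subset $J$ of $\{X^{(i)}_1,\dots,X^{(i)}_k\}$ that is algebraically dependent on $Y'_i$. Let $G$ be its irreducible relation.

For $\xi\in J$, extend $(J\setminus\{\xi\})\cup\{w_g\}$ to a transcendence basis of coordinates on $Z_i$. Use it in place of the corresponding part of $E_0$. The resulting basis $E$ has $\Pi(E)=\Pi(E_0)$.

By (8) and (9), $\deg_\xi G=O(1)$ for each $\xi\in J$. They also show that the hypersurface $G=0$ has a Zariski dense set of points of height $o(T)/M_i=o(h_i)$. Up to a scalar, the coefficients of $G$ are determined by vanishing at boundedly many of these points. By Cramer's rule we may take $h(G)=o(h_i)$. But $G(x^{(i)})=0$, which contradicts genericity. ∎

## 5. The main inequality

Suppose that, for all $i,j$ and all $v\in S$,
$$|L_{v,j}(x^{(i)})|_v\le|x^{(i)}|_v\,e^{-u_{ivj}h_i},\qquad0\le u_{ivj}\le u^*.\tag{11}$$
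Let $\ell_{v,i}$ be the vector of forms $F_{v,i}(z_g,a^{(i)})X^{(i)}$.

Let $W$ be the space of functions on $\mathcal X$ given by polynomials of degree less than $D_g$ in $z_g$, of degree at most $M_i$ in $a^{(i)}$, and homogeneous of degree $d_i$ in $X^{(i)}$. A *$v$-term* is a product
$$\prod_gw_g^{j_g}\prod_i(a^{(i)})^{\mu_i}(X^{(i)})^{\nu_i}\ell_{v,i}^{\,b_i}$$
with these same degree conditions in $a^{(i)}$ and $X^{(i)}$. We require $j_g<D_g$ for finite $v$. For archimedean $v$ we require $j_g\le CD_g$, where $C$ is any fixed large constant. The *gain* of the term is
$$\frac1T\Bigl(\sum_{i,j}b_{ij}u_{ivj}h_i+\sum_gj_g\log\gamma_g\Bigr),$$
with the second sum omitted for finite $v$. Let $W_v(\omega)\subset W$ consist of the functions that are linear combinations of $v$-terms of gain at least $\omega$.

**Proposition 10.** *Let $\omega_v\ge0$ for $v\in S$. If eventually $\dim\bigcap_{v\in S}W_v(\omega_v)\ge c\dim W$ with a fixed $c>0$, then*
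$$\sum_{v\in S}n_v\omega_v\le m+l\lambda+o(1).$$

*Proof.* *Construction.* Choose a basis of $W$ consisting of monomials in $w,a,X$. For each $v\in S$, choose among the $v$-terms of gain at least $\omega_v$ a basis of their span. That span lies in a sum of boundedly many spaces of the form (monomial in the $z_g$)$\cdot W$, so it has dimension $O(\dim W)$.

We seek one function $P$ expressed in all these bases. This is a linear system in $O(\dim W)$ unknowns, whose solution space has dimension at least $c\dim W$. The solution space is defined over a number field independent of $T$.

As equations we use evaluation at a Zariski dense set of points of $\mathcal X$. Give general root-of-unity values to the $w_g$, to $\tau$ suitable coordinates of each $a^{(i)}$, and to $X^{(i)}_1,\dots,X^{(i)}_k$. All coordinates of index $i$ then have height $o(h_i)$. By Lemma 8, each equation has height $o(T)$.

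Since $\log\dim W=O(\log T)$, (C) gives a nonzero solution vector $\mathbf c$ with $h(\mathbf c)=o(T)$. Normalize one of its entries to be $1$. The resulting $P$ is small and nonzero on $\mathcal X$.

Fix $\vartheta$. By Proposition 9, the expansion of $P\circ\pi$ at $p^0$ has a nonzero coefficient $\Theta$ of least weight, and that weight is less than $\vartheta$. We bound $\Theta$ by Cauchy's inequality at every place of a number field containing the data. Write $a',x'$ for the components of index $i$ after applying (5) and $\pi$.

*Archimedean places.* Take $|t_g|$ at most a small constant, and $|s_i|\le e^{-u^*h_i}/(CB_{i,v})$. The fixed projection onto $B$ is analytic near $b^0$ and fixes the leaf. Hence
$$a'=\alpha(z_g)+O(e^{-u^*h_i}),\qquad x'=x^{(i)}+O(e^{-u^*h_i}).$$
By (2), (11) and Lemma 8, the $j$-th component of $\ell_{v,i}$ is $O(|x^{(i)}|_ve^{-u_{ivj}h_i})$. Also $|w_g|\le2/\gamma_g$. Using the expression of $P$ in $v$-terms, we find on this polydisc
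$$\log|P\circ\pi|_v\le\log|\mathbf c|_v+\sum_id_i\log|x^{(i)}|_v-\omega_vT+o(T).$$

*Finite places.* Use the truncated expansion, which has the same coefficient $\Theta$. The differential equation gives a positive integer $C_1$ such that all $C_1^j\alpha^{(j)}(1)$ are integral. Let $N$ be the largest $N_i$ in the group $g$. Then $\gamma(N)^{qj}/j!$ is integral for $j\le N$.

Give $t_g$ the radius $|C_1\gamma(N)^q|_v/B_v$. Give $s_i$ the radius $1/B_{i,v}$, multiplied by $e^{-u^*h_i}$ if $v$ lies above $S$. In the corresponding Gauss norm, $|a'|_v\le1$ and $|x'|_v\le|x^{(i)}|_v$. Above $S$, the previous bound for $\ell_{v,i}$ holds too. Thus
$$\log|P\circ\pi|_v\le\log|\mathbf c|_v+\sum_id_i\log|x^{(i)}|_v-\sum_gD_g\log|\gamma_g|_v,$$
with the additional term $-\omega_vT+o(T)$ above $S$.

*Product formula.* By (4), the sum over all places of $n_v\log(1/\text{radius})$ is $O(\log\gamma_g)$ for $t_g$ and $O(h_i)$ for $s_i$. So Cauchy's inequalities lose at most $C\vartheta T$ in total, with $C$ independent of $\vartheta$. Therefore
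$$0=\sum_v n_v\log|\Theta|_v\le\sum_id_ih_i+\sum_gD_g\log\gamma_g-T\sum_{v\in S}n_v\omega_v+C\vartheta T+o(T).$$
The first two sums total at most $(m+l\lambda)T$, and $\vartheta$ is arbitrary. ∎

## 6. Counting

Consider one group, with parameters $z,D,\gamma$, and let $W$ be the space above for that group alone. Let $\mathcal S_{i,d}$ be the degree $d$ part of the homogeneous coordinate ring of the projective closure of $Y_i$. Put
$$\mathcal M=\bigotimes_i\,(R_{M_i}\otimes\mathcal S_{i,d_i}),$$
the outer product being over $\overline{\mathbb Q}[z]$. This module is free, of rank $\rho$ say. We have $W\subset\mathcal M$ and $\dim W\ge D\rho$.

**Lemma 11.** *Let $v$ be archimedean and $0\le\omega=O(1)$. Let $\mathcal M(u)$, for $u\le\omega$, be decreasing submodules of $\mathcal M$, equal to $\mathcal M$ for $u\le0$. Assume that:*

- *$\mathcal M(u)$ is generated by $v$-terms of gain at least $u$;*
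- *the $z$-power torsion of $\mathcal M/\mathcal M(u)$ is killed by $z^c$, where $c=o(D)$;*
- *$\mathcal M/\mathcal M(u)$ has rank at most $p(u)\rho$, where $p$ is bounded and nondecreasing.*

*Then*
$$\frac{\operatorname{codim}W_v(\omega)}{\dim W}\le\frac1\lambda\int_0^\omega p(u)\,du+o(1).$$

*Proof.* Put $\delta=(\log\gamma)/T$, $j_0=\lceil\omega/\delta\rceil$ and $\mathcal N=\sum_{j=0}^{j_0}z^j\mathcal M(\omega-j\delta)$. Then $\mathcal N$ contains $z^{j_0}\mathcal M$. It also contains $z^{j+c}$ times the $z$-saturation of $\mathcal M(\omega-j\delta)$. Counting in the successive quotients $z^j\mathcal M/z^{j+1}\mathcal M$ gives
$$\dim\mathcal M/\mathcal N\le\rho\Bigl(c+\sum_{j<j_0}p(\omega-j\delta)\Bigr)\le D\rho\Bigl(\frac1\lambda\int_0^\omega p+o(1)\Bigr).$$

It remains to show that $W\cap\mathcal N\subset W_v(\omega)$, which requires a bound for degrees in $z$. The ideal of $B$, homogenized in $a$, is finitely generated. So the relations among the monomial generators of $\mathcal M$ are generated over $\overline{\mathbb Q}[z]$ by relations of bounded degree in $z$.

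Write a polynomial representing an element of $W\cap\mathcal N$ as a $\overline{\mathbb Q}[z]$-combination of these relations and of the generators of $\mathcal N$. Reduce all coefficients of the combination modulo $z^{j_0}$. The error is divisible by $z^{j_0}$ and has degree $O(D)$ in $z$. Its monomials are $v$-terms of gain at least $\omega$. ∎

### Proof of Theorem 2(a)

It suffices to treat primitive $x$. Put $u^*=\frac92(n-1)+\varepsilon$, and suppose that infinitely many primitive $x$ satisfy $|\Lambda(x)|\le|x|^{1-u^*}$. Let $K$ be a large Galois field, let $S$ be its set of archimedean places, and put $L_v=\Lambda$ for all $v\in S$. Then (11) holds with $u_{iv1}=u^*$.

Apply Lemma 7, and choose lacunary tuples. Take $\lambda=1$, and take $\kappa$ so large that
$$\beta:=(k+\tau/\kappa)/u^*<2/9.$$

Consider one index, omitted from the notation. For $0<u\le3$, put
$$b=\Bigl\lceil\frac{uT}{u^*h}\Bigr\rceil,\qquad\mathcal M(u)=\ell_v^{\,b}\,(R_{M-b}\otimes\mathcal S_{d-b}).$$
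The untruncated form $F_vX$ is nonzero in $\mathcal R\otimes\mathcal S$, since its value at $(b^0,x)$ is $\Lambda(x)\neq0$. By Lemma 6, multiplication by $\ell_v^b$ is injective, and the $z$-power torsion of its cokernel is killed by $z^{O(d)}$. Moreover,
$$\frac{\operatorname{rank}\mathcal M(u)}{\rho}=\Bigl(1-\frac u{\kappa u^*}\Bigr)^\tau\Bigl(1-\frac u{u^*}\Bigr)^k+o(1)\ge1-\beta u+o(1).$$
By Lemma 11, $W_v(\omega)$ has relative codimension at most $\beta\omega^2/2+o(1)$, uniformly for $0\le\omega\le3$.

Choose a basis of $W$ adapted to this filtration. Assign to each basis vector the largest $\omega\in[0,3]$ for which it lies in $W_v(\omega)$. The mean of these numbers is at least
$$\int_0^3(1-\beta\omega^2/2)\,d\omega-o(1)=3-\tfrac92\beta-o(1)\ge2+2\eta,$$
for a fixed $\eta>0$ independent of $m$.

The space $W$ for all $m$ indices is the tensor product of these spaces, and gains add. By Chebyshev's inequality, $W_v((2+\eta)m)$ has relative codimension at most $9/(\eta^2m)$. Choose $m$ so that this is at most $1/(2|S|)$. Proposition 10 now gives $(2+\eta)m\le2m+o(1)$, a contradiction. ∎

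### Generic solutions of (1)

In Theorem 3, we may scale the forms, decrease $\varepsilon$ and discard finitely many points so that $|L_{v,j}(x)|_v\le|x|_v$ always holds. Put $u^*=(n+\varepsilon)[K:\mathbb Q]$. For a solution $x$, put
$$u_{vj}=\min\Bigl(u^*,\ \frac1{h(x)}\log\frac{|x|_v}{|L_{v,j}(x)|_v}\Bigr).$$
Then
$$\sum_{v,j}n_vu_{vj}\ge n+\varepsilon.\tag{12}$$

**Proposition 12.** *The heights of a generic sequence of solutions of (1) form a sparse set. Under the hypotheses of Theorem 3(b), no such sequence exists.*

*Proof.* Consider clustered $m$-tuples from the sequence. Here $Y_i=\mathbb A^{n-1}$. Choose exponent vectors $b_i$ with $|b_i|=d_i$ uniformly and independently, and let $\Xi_v$ be the gain of $\prod_i\ell_{v,i}^{b_i}$. It is a sum of $m$ independent variables with values in $[0,u^*]$, and
$$\mathbb E\,\Xi_v=\frac1n\sum_{i,j}u_{ivj}+o(1).$$
For finite $v$, the forms $\ell_{v,i}$ are constant and independent. So $W_v(\omega)$ has relative codimension at most $\Pr(\Xi_v<\omega)$.

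For archimedean $v$, the substitution $X^{(i)}\mapsto\ell_{v,i}$ defines a map
$$R_{M_i-d_i}\otimes\mathcal S_{i,d_i}\longrightarrow R_{M_i}\otimes\mathcal S_{i,d_i}.$$
Composing it with substitution by the adjugate matrix gives multiplication by $(\det F_{v,i})^{d_i}$. We have $\det F_v(b^0)\ne0$. By Lemma 6, the map is injective, and its elementary divisors have order $O(d_i)$ at $z=0$. Those of the tensor product of these maps therefore have order $O(\sum d_i)=o(D)$.

For $u>0$, let $\mathcal M(u)$ be the image of the direct summand spanned by the exponents $(b_i)$ of gain at least $u$. Lemma 11 applies with $p(u)=\Pr(\Xi_v<u)+m\tau/\kappa+o(1)$. It gives
$$\frac{\operatorname{codim}W_v(\omega)}{\dim W}\le\frac1\lambda\Bigl(\int_0^\omega\Pr(\Xi_v<u)\,du+\frac{\omega m\tau}\kappa\Bigr)+o(1).\tag{13}$$

*Case (b).* Here $S$ has one element and $n_v=1$. Take $m=1$, $\omega=u^*$ and $\lambda=u^*-1-\varepsilon/(2n)$. By (12), the integral in (13) equals
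$$u^*-\mathbb E\,\Xi_v\le\lambda-\varepsilon/(2n)+o(1).$$
For large $\kappa$, the right side of (13) is therefore at most a constant less than $1$. Proposition 10 gives $u^*\le1+\lambda+o(1)$, which is false.

*General case.* Suppose that the heights are not sparse. Then clustered sequences of $m$-tuples exist for every $m$. Indeed, otherwise there is $\Omega$ such that, for large $X$, the interval $[X,X^{1+1/\Omega}]$ contains no $m$ heights with successive ratios greater than $\Omega$. The heights in it are then covered by $m$ intervals $[Y,\Omega Y]$, and this implies sparseness.

Fix $0<\eta<\varepsilon/(n(2|S|+1))$, and take
$$\lambda=\eta m,\qquad\omega_v=\max\Bigl(0,\ \frac1n\sum_{i,j}u_{ivj}-2\eta m\Bigr).$$
Chebyshev's inequality gives $\Pr(\Xi_v<u)\le m(u^*)^2/(\mathbb E\,\Xi_v-u)^2$ for $u<\mathbb E\,\Xi_v$. So at every $v\in S$, the relative codimension of $W_v(\omega_v)$ is at most
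$$\frac{(u^*)^2}{\eta^2m}+\frac{u^*m\tau}{\eta\kappa}+o(1).$$
Choose $m$, and then $\kappa$, so that this is less than $1/(2|S|)$. Proposition 10 and (12) give
$$m(1+\varepsilon/n)-2\eta m|S|\le m+\eta m+o(1).$$
This contradicts the choice of $\eta$. ∎

## 7. Proof of Theorem 3

In case (a), enlarge $K$ so that it is also totally complex. In both cases we then have $L_v\in\mathrm{GL}_n(K_v)$. We shall turn the solutions outside finitely many subspaces into generic solutions for exterior powers of the $L_v$.

Let $x$ be a solution of large height $H=H(x)$. Let $\mathfrak B$ be the box with $A_{v,j}=|x|_vH^{-u_{vj}}$ for $v\in S$, and $A_{v,j}=|x|_v$ otherwise. It contains $x$, and $H^{-C}\le\operatorname{vol}\mathfrak B\le H^{-\varepsilon}$ by (12).

Let $g_1,\dots,g_n$ realize its successive minima $\lambda_j$, and put $V_j=\langle g_1,\dots,g_j\rangle$. By the product formula and (D),
$$H^{-C}\le\lambda_j\le H^C,\qquad\lambda_1\le1,\qquad\lambda_n\gg H^{\varepsilon/n}.$$
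So there is $k<n$ with $\lambda_{k+1}>1$ and $\lambda_{k+1}/\lambda_k\gg H^{\varepsilon/n^2}$. In particular $x\in V_k$.

*Step 1: Davenport's lemma.* For archimedean $v$, put $\phi_{v,i}=L_{v,i}/A_{v,i}$. Renumber these forms so that, for every $j$, all of them are $\ll\max_{i\le j}|\phi_{v,i}|$ on $V_j\otimes K_v$. This is done by downward induction on $j$: take a relation on $V_j$ among the remaining $j+1$ forms, and drop the form with the largest coefficient.

We construct vectors $y_j=g_j-\sum_{i<j}\beta_{ji}y_i$, with $\beta_{ji}\in\mathcal O_K$, such that
$$|\phi_{v,i}(y_j)|\ll\min(\lambda_i,\lambda_j).\tag{14}$$
At each archimedean $v$, choose $\xi_{iv}\in K_v$ so that $\sum_{i<j}\xi_{iv}y_i$ agrees with $g_j$ on the first $j-1$ forms. All the forms are $O(\lambda_j)$ on this sum. Choose $\beta_{ji}\in\mathcal O_K$ within bounded distance of $(\xi_{iv})_v$. Then (14) follows by induction. The $y_j$ still satisfy the conditions of $\mathfrak B$ at the finite places.

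*Step 2: exterior powers.* Put $n'=\binom nk$. For $|J|=n-k$, put
$$L'_{v,J}=\bigwedge_{j\in J}L_{v,j},\qquad y_J=\bigwedge_{j\in J}y_j,\qquad\lambda_J=\prod_{j\in J}\lambda_j.$$
Let $J_0=\{k+1,\dots,n\}$. Put $\lambda'_J=\lambda_J$ for $J\ne J_0$, and $\lambda'_{J_0}=\lambda_{J_0}\lambda_k/\lambda_{k+1}$. Define a box $\mathfrak B'\subset K^{n'}$ by $A'_{v,J}=\prod_{j\in J}A_{v,j}$, multiplied by $C\lambda'_J$ at archimedean places.

By (14), $\mathfrak B'$ contains all $y_I$ with $I\neq J_0$, because $\lambda_I\le\lambda'_{J_0}$ for these $I$. They span a hyperplane $V'$, which determines $V_k$. By (D), for a fixed $\eta>0$,
$$\operatorname{vol}\mathfrak B'\ll\lambda_k/\lambda_{k+1}\ll H^{-3\eta},\qquad\prod_v\max_J(A'_{v,J})^{n_v}\le H^C.$$
Up to order and signs, the system of forms $L'$ depends only on $k$.

*Step 3: either $V'$ lies in a fixed finite set, or $h(V')\gg\log H$.* Define $\psi\in K^{n'}$ by $\psi\cdot y=\det((y_I)_{I\ne J_0},y)$. Write $\psi\cdot y=\sum_J\psi_{v,J}L'_{v,J}(y)$. Cramer's rule gives
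$$|\psi_{v,J}|_v\,A'_{v,J}\le C_v\prod_IA'_{v,I},\tag{15}$$
with $C_v=1$ outside $S$.

For $v\in S$, each nonzero $\psi_{v,J}$ satisfies $|\psi_{v,J}|_v\gg|\psi|_vH(\psi)^{-C}$. At finite places this is Liouville's inequality. At archimedean places, $(\det L'_v)\psi_{v,J}$ is a fixed linear form in $\psi$ with coefficients in $\mathbf E$. The bound follows from Theorem 2(a), after scaling $\psi$ to be integral and expanding it in an integral basis of $K$.

There are finitely many patterns of vanishing of the $\psi_{v,J}$, $v\in S$. For each pattern that occurs, fix one nonzero $\psi^0\in K^{n'}$ having it. Take the $\psi^0$ with the same pattern as $\psi$. For $y\in\mathfrak B'$, (15) gives
$$\prod_v|\psi^0\cdot y|_v^{n_v}\ll\prod_v\ \max_{J:\,\psi_{v,J}\ne0}(A'_{v,J})^{n_v}\ll H(\psi)^C\operatorname{vol}\mathfrak B'.$$
If $h(\psi)\le\eta_1\log H$ for a small fixed $\eta_1>0$, this is less than $1$. Then $\psi^0\cdot y=0$ on $\mathfrak B'$, so $V'=\ker\psi^0$.

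Thus, outside finitely many proper subspaces, every solution $x$ has $h(\psi)>\eta_1\log H$.

*Step 4: a generic point of $V'$.* For the remaining solutions, consider the vectors
$$x'=\sum_{I\ne J_0}t_Iy_I,\qquad t_I\in\mathbb Z,\quad1\le t_I\le H^{\eta/n'}.$$
They satisfy $H(x')\le H^C$ and
$$\prod_{v\in S}\prod_J\left(\frac{|L'_{v,J}(x')|_v}{|x'|_v}\right)^{n_v}\le H^{-\eta}H(x')^{-n'}.$$
So they solve (1) for $L'$, with a fixed $\varepsilon'>0$.

Fix $\delta$, and take $\eta_\delta>0$ small. A nonzero form over $K$ of degree $\delta$ and height at most $\eta_\delta\log H$ cannot vanish on $V'$. Otherwise it would be divisible by $\psi\cdot X$, contrary to Gelfond's inequality for heights of factors. It therefore vanishes at a proportion $O(H^{-\eta/n'})$ of the vectors $x'$. There are only $O(H^{C_\delta\eta_\delta})$ such forms. So the proportion of $x'$ at which one of them vanishes tends to $0$.

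By a diagonal argument over $\delta$, we can choose one $x'$ for each $x$ so that, for every $\delta$, it eventually avoids all these forms. The case $\delta=1$ gives $h(x')\gg\log H$. Hence $h(x')\asymp h(x)$. For each $k$, the chosen points form a finite set or a generic sequence.

By Proposition 12, the heights of the remaining solutions form a sparse set. In case (b), the system $L'$ again has coefficients in $\mathbf E_K$, so only finitely many solutions remain. ∎

## 8. The remaining statements

**Proof of Theorem 2(b) and (c).** First consider primitive solutions in a rational subspace $V$, and argue by induction on $\dim V$. Dimension $1$ is trivial.

Let $\dim V\ge2$, and consider the solutions whose largest coordinate is $x_{j_0}$. The form $\Lambda$ is nonzero on $V$. Together with the $X_j$, $j\ne j_0$, it spans all linear forms. Complete $\Lambda$ to a basis of the forms on $V$ using such $X_j$. The product of the absolute values of these forms at $x$ is at most $|x|^{-\varepsilon}$. Apply Theorem 3 in a basis of $V\cap\mathbb Z^n$, and apply the induction hypothesis to the exceptional subspaces.

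If $x=tx'$ is a solution with $x'$ primitive and $t\geq1$, then $x'$ is also a solution. Moreover $t\le1/|\Lambda(x')|\ll|x'|^C$ by part (a). So the conclusions extend to all solutions. ∎

**Proof of Theorem 1.** Choose a basis $\theta_1,\dots,\theta_n$ of the module of values. Then $P(f(\xi))=\Lambda(x)$ with $x\in\mathbb Z^n$ and $|x|\ll|P|$. If $x=0$, then $P$ lifts by Beukers' theorem. If $x\neq0$, Theorem 2(a) and (c) give lower bounds that exclude the stated inequalities for small $c$.

Finally, suppose that $x\ne0$ and $|\Lambda(x)|<|P|^{1-n-\varepsilon}$. Theorem 2(a) gives $|P|\ll|x|^C$. So for large $|P|$ we have $\log|P|\asymp\log|x|$, and Theorem 2(b) applies with $\varepsilon/2$. ∎

**Proof of Corollary 4.** For (a), apply Theorem 2 to $1,\theta,\dots,\theta^n$, and use Dirichlet's principle for the lower bounds. For (b), apply Theorem 2(a) to $1,\theta$.

For (c), suppose that there are $O(N)$ blocks of length $N$. Then two equal blocks of length $2N$ start after positions $r<s=O(N)$. If $s-r<N/2$, the digits there have period $s-r$, and we replace $s-r$ by a multiple of it in $[N/2,N]$. In all cases we obtain $r,s=O(N)$ and an integer $a$ with
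$$s-r\ge N/2,\qquad|(b^s-b^r)\theta-a|\le b^{-N}.$$

The points $x_N=(b^s,b^r,a)$ have $h(x_N)\asymp N$. Take the forms $X_1,\ X_2,\ \theta X_1-\theta X_2-X_3$ at infinity, and the coordinate forms at the primes dividing $b$. Then the $x_N$ solve (1) for some $\varepsilon>0$.

Their heights are not sparse, even after finitely many are removed. By Theorem 3(a), infinitely many of them satisfy one nontrivial rational relation $c_1b^s+c_2b^r+c_3a=0$. Dividing by $b^s$ and letting $N\to\infty$ gives $c_1+c_3\theta=0$. So $c_1=c_3=0$, and then $c_2=0$, a contradiction.

The last assertion follows because an automatic sequence has $O(N)$ blocks of length $N$ (Cobham; see [AB]). ∎
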